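\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}

\title[Global attraction to long-range kinks]{Global attraction to kinks with a long-range tail for scalar fields on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study scalar fields on the line whose potential has a massless vacuum. The other vacua may be massive, as in the $\phi^8$, $\phi^{10}$ and $\phi^{12}$ models. We prove that every finite energy solution which tends to the massless vacuum at one end of the line either disperses, or converges on that side to the sum of a travelling kink and outgoing radiation. In particular, every kink with a power-like tail is asymptotically stable in the energy space.
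\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a smooth nonnegative function on $\R$. Consider the scalar field equation
\begin{equation}
\label{eq:main}
\partial_t^2\phi-\partial_x^2\phi+W'(\phi)=0,\qquad (t,x)\in\R\times\R,
\end{equation}
for real initial data with finite energy
$$E=\int_\R\Big(\frac12\phi_t^2+\frac12\phi_x^2+W(\phi)\Big)dx.$$
The zeros of $W$ are called \emph{vacua}. We assume throughout that there is at least one vacuum, that each vacuum is a zero of finite order, and that $\sqrt W$ is integrable neither at $+\infty$ nor at $-\infty$. Then finite energy solutions are global, $E$ and the momentum $P=-\int\phi_t\phi_x\,dx$ are conserved, and the limits $\phi(t,\pm\infty)$ are vacua which do not depend on $t$. A vacuum $\omega$ is \emph{massive} if $W''(\omega)>0$, and \emph{massless} if $W''(\omega)=0$. The examples to keep in mind are the $\phi^{2n+4}$ models
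\begin{equation}
\label{eq:model}
W(\phi)=\frac12\phi^{2n}(1-\phi^2)^2,\qquad n\geq2,
\end{equation}
which have the massless vacuum $0$ and the massive vacua $\pm1$.

A \emph{kink} is a nonconstant stationary solution with finite energy. Kinks joining two massive vacua have exponential tails, and have been studied extensively:
\begin{itemize}
\item They are orbitally stable \cite{HPW}. For the sine-Gordon equation, inverse scattering describes large solutions with decaying data \cite{CLL}, and explicit wobbling kinks show that asymptotic stability in the energy space is false.
\item For nonintegrable models, the known results on asymptotic stability concern small perturbations, and depend on spectral properties of the linearized operator. See \cite{KK} for data in weighted spaces, \cite{KMM} for odd perturbations of the $\phi^4$ kink, \cite{KMMV} for general perturbations under a repulsivity condition, and \cite{CLY} for moving kinks with an internal mode.
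\end{itemize}

At a massless vacuum the tail decays only like a power. Such long-range kinks, especially those of \eqref{eq:model}, are the subject of many formal and numerical studies \cite{Lohe,KCS,Manton,CDD}. Their linearized operator has no spectral gap, and the case is set aside in \cite[Remark 2.1]{KMMV} as requiring a separate study. To our knowledge, no asymptotic stability result has appeared for them. The closest rigorous results concern the potential $|\phi|^{p+1}$, which has no kink. There, solutions decay uniformly and their energy concentrates near the light cone, although they do not behave like free waves \cite{LT,WY,Shen}.

We show here that one massless end is enough for a kink to be asymptotically stable, and that in fact no smallness is needed. We begin with the stationary solutions.

\begin{proposition}
\label{P:kinks}
The kinks are the strictly monotone solutions of $(H')^2=2W(H)$ joining two consecutive vacua. There is exactly one, up to translation, for each ordered pair of consecutive vacua. If $\omega=H(+\infty)$ is a zero of $W$ of order $2n\geq4$, then $|H(x)-\omega|\sim Ax^{-1/(n-1)}$ as $x\to+\infty$, for some $A>0$.
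\end{proposition}

For $|v|<1$ we let $\gamma_v=(1-v^2)^{-1/2}$, $H_v(x)=H(\gamma_vx)$ and $\vec H_v=(H_v,-vH_v')$, so that $H_v(x-vt)$ solves \eqref{eq:main}. We write $\vec\phi=(\phi,\phi_t)$ and, for an interval $I$,
$$\|(f,g)\|_I=\|f\|_{L^\infty(I)}+\|f'\|_{L^2(I)}+\|g\|_{L^2(I)}.$$

\begin{theorem}
\label{T:main}
Let $\phi$ be a finite energy solution of \eqref{eq:main} such that $\omega=\phi(0,+\infty)$ is massless. Then one of the following holds as $t\to+\infty$.
\begin{enumerate}
\item[(i)] $\|\phi(t)-\omega\|_{L^\infty(\R)}\to0$, and $\|\vec\phi(t)-(\omega,0)\|_{(-wt,wt)}\to0$ for all $w\in(0,1)$.
\item[(ii)] There exist a kink $H$ with $H(+\infty)=\omega$, a velocity $v\in(-1,1)$ and a $C^1$ function $X$ with $X'(t)\to v$ such that, for all $R>0$ and $w\in(v,1)$,
\begin{gather}
\label{eq:conv}
\big\|\vec\phi(t)-\vec H_v(\cdot-X(t))\big\|_{(X(t)-R,\,wt)}\longrightarrow0,\\
\label{eq:outgoing}
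\sup_{x\geq wt}|\phi(t,x)-\omega|+\int_{wt}^{+\infty}\Big((\phi_t+\phi_x)^2+W(\phi)\Big)dx\longrightarrow0.
\end{gather}
\end{enumerate}
\end{theorem}

There are symmetric statements for $t\to-\infty$ and for the end $x\to-\infty$. Case (i) is impossible when $\phi(0,-\infty)\neq\omega$. Thus for \eqref{eq:model}, every finite energy solution going from $\pm1$ to $0$ produces an exact kink with a definite velocity. We assume no symmetry, no additional decay of the data, and nothing on the spectrum of the kink.

\begin{remark}
Theorem \ref{T:main} says nothing about the region far behind the kink. In this generality, solutions near a massive vacuum need not decompose into kinks and radiation. For example, our assumptions allow $W(\phi)=1-\cos(\phi-1)$ near $\phi=1$, and then all small sine-Gordon breathers solve \eqref{eq:main}. We do not know whether \eqref{eq:model} has breathers around $\pm1$. By \eqref{eq:conv}, any such bound state eventually leaves every bounded neighbourhood of the kink.
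\end{remark}

We deduce Theorem \ref{T:main} from a result which holds for all solutions, whatever their limits at infinity. It states that every expanding region occupied by a massless vacuum is asymptotically empty, and is bounded by exact kinks.

\begin{theorem}
\label{T:sectors}
Let $\phi$ be a finite energy solution of \eqref{eq:main}, and let $\delta>0$ be small enough. There is a finite set $V\subset(-1,1)$ with the following properties. To each component $I=(v,v')$ of $(-1,1)\setminus V$ corresponds a vacuum $\omega_I$ such that, for every compact $I'\subset I$, one has $|\phi(t,x)-\omega_I|<\delta$ when $x/t\in I'$ and $t$ is large. If $\omega_I$ is massless, then as $t\to+\infty$:
\begin{enumerate}
\item[(a)] $\|\vec\phi(t)-(\omega_I,0)\|_{(wt,w't)}\to0$ whenever $v<w<w'<v'$.
\item[(b)] If $v>-1$, there exist a kink $H$ with $H(+\infty)=\omega_I$ and a $C^1$ function $X$ with $X'(t)\to v$ such that \eqref{eq:conv} holds for all $R>0$ and $w\in I$. The symmetric statement holds at $v'$ if $v'<1$.
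\end{enumerate}
\end{theorem}

The proof has two parts. The first is a rigidity result, Proposition \ref{P:rigidity}: a solution which sends no energy into its massless side, in either time direction, is a vacuum or a travelling kink. We follow here the channel of energy strategy of Duyckaerts, Kenig and Merle \cite{DKM11,DKM13}. Since small solutions are not close to free waves, the linear exterior energy estimate is replaced by a nonlinear one, obtained from the momentum flux.

The second part shows that all local limits of a solution are nonradiative. The difficulty is that the kink may exchange momentum forever with the massive side, where we have no control on the dynamics. We prove that the potential of the stress-energy tensor is convex along timelike lines up to an error of sublinear size (Lemma \ref{L:convex}). This estimate holds for massive and massless vacua alike, and requires no information on bound states.

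The next corollary gives asymptotic stability in the sense of \cite[Definition 1]{KMMV}.

\begin{corollary}
\label{C:stability}
Let $H$ be a kink with at least one massless end, $M=\int(H')^2$, $v_0\in(-1,1)$ and $\eps>0$. There exists $\eta>0$ such that the following holds. If $\phi$ is a solution of \eqref{eq:main} with the same limits as $H$ at $\pm\infty$, and $\gamma_{v_0}(E-v_0P)\leq M+\eta$, then
\begin{equation}
\label{eq:orbital}
\sup_{t\in\R}\,\inf_{a\in\R}\big\|\vec\phi(t)-\vec H_{v_0}(\cdot-a)\big\|_\R\leq\eps.
\end{equation}
Moreover, there exist $v_\pm\in(-1,1)$ with $|v_\pm-v_0|\leq\eps$ and $X\in C^1(\R)$ such that, for all $R>0$,
$$\lim_{t\to\pm\infty}X'(t)=v_\pm,\qquad\lim_{t\to\pm\infty}\big\|\vec\phi(t,X(t)+\cdot)-\vec H_{v_\pm}\big\|_{(-R,R)}=0.$$
\end{corollary}

The assumptions are satisfied when $\vec\phi(0)-\vec H_{v_0}$ is small in $H^1\times L^2$. We also obtain the possible outcomes of a kink-antikink collision in the massless vacuum.

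\begin{corollary}
\label{C:vacuum}
Let $W$ be given by \eqref{eq:model}, and let $\phi$ be a finite energy solution with $\phi(0,\pm\infty)=0$. Either case (i) of Theorem \ref{T:main} holds, or case (ii) and its mirror image both hold and the distance between the two kinks tends to infinity. The second alternative requires $E^2-P^2\geq4M^2$, where $M=\frac2{(n+1)(n+3)}$.
\end{corollary}

Several other ideas in the proof come from earlier work. Deducing asymptotic stability from a Liouville theorem for limit solutions is the method of Martel and Merle \cite{MM}. Channels of energy were used for topological solitons in \cite{KLS}. After exchanging $t$ and $x$, a long-range tail becomes a blow-up solution of the one-dimensional focusing wave equation. Step 3 of our rigidity proof accordingly uses the Lyapunov functional of Antonini and Merle \cite{AM} and the classification of self-similar profiles of Merle and Zaag \cite{MZ07}, and Proposition \ref{P:rigidity} is related to their Liouville theorem \cite{MZ08}. Virial identities like \eqref{eq:virial} are used in \cite{LT,Shen}. Finally, the asymptotic velocities of Subsection \ref{SS:velocity} play the same role as in $N$-body scattering \cite{Graf,Der}. Apart from the standard Cauchy theory, we prove everything that we use.

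Section \ref{S:prelim} contains the basic identities, the convexity estimate and the existence of asymptotic velocities. The rigidity result and the two theorems are proved in Section \ref{S:classification}, and the two corollaries in Section \ref{S:further}.

\subsection*{Notations}
We let $\partial_\pm=\partial_x\pm\partial_t$ and $\Box=\partial_+\partial_-=\partial_x^2-\partial_t^2$, so that \eqref{eq:main} reads $\Box\phi=W'(\phi)$. The distance from $\phi\in\R$ to the set of vacua is $d(\phi)$. The notation $a\lesssim b$ means $a\leq Cb$, and $a\approx b$ means $a\lesssim b\lesssim a$. Constants may depend on $W$ and on the solution under consideration.

\section{Preliminaries}
\label{S:prelim}

\subsection{Cauchy theory and conservation laws}
Let $G$ be a primitive of $\sqrt{2W}$. It is a homeomorphism of $\R$, and $\int|\partial_xG(\phi)|\,dx\leq E$. Hence finite energy data have limits at $\pm\infty$, which are vacua, and $\|\phi\|_{L^\infty}$ is controlled by $E$ and these limits. D'Alembert's integral equation then gives, in the usual way, a global bounded solution, which is unique among locally bounded solutions. It satisfies $\phi_t,\phi_x,\sqrt{W(\phi)}\in C(\R,L^2)$, and it is uniformly H\"older continuous of exponent $1/2$ on $\R^2$. For all $t,\sigma\in\R$ and almost all $x$,
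\begin{equation}
\label{eq:char}
(\partial_\pm\phi)(t\mp\sigma,x+\sigma)-(\partial_\pm\phi)(t,x)=\int_0^\sigma W'\big(\phi(t\mp\sigma',x+\sigma')\big)\,d\sigma'.
\end{equation}
The energy density, the momentum density and the pressure are
$$e=\frac12(\phi_t^2+\phi_x^2)+W(\phi),\qquad q=-\phi_t\phi_x,\qquad\pi=\frac12(\phi_t^2+\phi_x^2)-W(\phi).$$
Note that $e\mp q=\frac12(\phi_t\pm\phi_x)^2+W(\phi)$. In the sense of distributions,
\begin{equation}
\label{eq:conservation}
\partial_te+\partial_xq=0,\qquad\partial_tq+\partial_x\pi=0.
\end{equation}
In particular, for $-\infty\leq x_1<x_2\leq+\infty$ and $2|t-t'|\leq x_2-x_1$,
\begin{equation}
\label{eq:speed}
\int_{x_1+|t-t'|}^{x_2-|t-t'|}e(t,x)\,dx\leq\int_{x_1}^{x_2}e(t',x)\,dx.
\end{equation}
For $|v|\leq1$, we let $q_v=q-ve$ and
$$\pi_v=\pi-2vq+v^2e=\frac12(\phi_t+v\phi_x)^2+\frac12(\phi_x+v\phi_t)^2-(1-v^2)W(\phi).$$
Let $\omega$ be a vacuum. Since $\frac12\Box(\phi-\omega)^2=\phi_x^2-\phi_t^2+(\phi-\omega)W'(\phi)$, we have for all $\theta\in\R$
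\begin{multline}
\label{eq:virial}
\pi_v+\frac\theta2(1-v^2)\Box(\phi-\omega)^2=\Big(\frac12-\theta\Big)(\phi_t+v\phi_x)^2+\Big(\frac12+\theta\Big)(\phi_x+v\phi_t)^2\\
+(1-v^2)\big(\theta(\phi-\omega)W'(\phi)-W(\phi)\big).
\end{multline}
If $\omega$ has order $2n\geq2$, then $(\phi-\omega)W'(\phi)=\big(2n+O(\phi-\omega)\big)W(\phi)$ near $\omega$. Taking $\theta=1/2$, we obtain that where $\phi$ is close to $\omega$,
\begin{equation}
\label{eq:anyvacuum}
\pi_v+\frac{1-v^2}4\Box(\phi-\omega)^2\geq-C|\phi-\omega|\,e.
\end{equation}

Only finitely many vacua $\omega$ lie within distance $1$ of the range of $\phi$. We fix $\delta\in(0,1)$ so small that each of them is at distance more than $3\delta$ from all other vacua and, if it is massless, satisfies $(s-\omega)W'(s)\geq\frac72W(s)$ for $|s-\omega|\leq\delta$. This is the smallness required in Theorem \ref{T:sectors}. Taking $\theta=1/3$, we obtain that if $\omega$ is massless, then on $\{|\phi-\omega|\leq\delta\}$,
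\begin{equation}
\label{eq:massless}
\pi_v+\frac{1-v^2}6\Box(\phi-\omega)^2\geq\kappa_v\,e,\qquad\kappa_v=\frac{(1-|v|)^2}6.
\end{equation}

\begin{lemma}
\label{L:small}
There exists $\alpha\in(0,1/4]$ such that for all $t$, all intervals $I$ of length at least $1$ and all $x\in I$,
$$d(\phi(t,x))\lesssim\Big(\int_IW(\phi(t,y))\,dy\Big)^\alpha.$$
\end{lemma}

\begin{proof}
On the range of $\phi$, $d$ is bounded and $W\gtrsim d^N$ for some $N\geq2$. Let $d_0=d(\phi(t,x))$. By H\"older continuity, $d(\phi(t,\cdot))\geq d_0/2$ on a subinterval of $I$ of length $\gtrsim d_0^2$. Thus the integral is $\gtrsim d_0^{N+2}$.
\end{proof}

\subsection{Stationary solutions}
\label{SS:stationary}
If $H$ is stationary, $(H')^2-2W(H)$ is constant, and this constant is zero when the energy is finite. Since $\sqrt{2W}$ is locally Lipschitz, the first two assertions of Proposition \ref{P:kinks} follow from the Cauchy-Lipschitz theorem.

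Assume that $0$ is a massless vacuum. We will use the notations
\begin{equation}
\label{eq:order}
W'(s)=bs^{2n-1}+O(s^{2n}),\qquad m=\frac1{n-1},\qquad bA^{2n-2}=m(m+1),
\end{equation}
where $n\geq2$ and $b,A>0$. Note that $0<m\leq1$, $mn=m+1$ and $m(2n-1)=m+2$. Let $k$ be a maximal solution of $k'=-\sqrt{2W(k)}$ with $k(0)>0$ small. It is defined and decreasing on an interval $(z_*,+\infty)$, it satisfies $k''=W'(k)$, and $k(+\infty)=0$. If it is bounded, then $z_*=-\infty$ and $k$ is a kink. Since $k'=-\sqrt{b/n}\,k^n(1+O(k))$, we have $k(z)\sim Az^{-m}$ as $z\to+\infty$. This completes the proof of Proposition \ref{P:kinks}.

Let $h=-k''/k'$. Then $h'=h^2-W''(k)$, and $W''(k(z))\sim(m+1)(m+2)z^{-2}$. Therefore, as $z\to+\infty$,
\begin{equation}
\label{eq:tail}
|k'(z)|\sim\frac{mA}{z^{m+1}},\qquad h(z)\sim\frac{m+1}z,\qquad(h'+h^2)(z)\sim\frac{m(m+1)}{z^2}.
\end{equation}
The function $h'+h^2$ is the transformed potential of \cite{KMMV}.

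\subsection{Almost convexity of the stress potential}
By \eqref{eq:conservation}, there is a $C^1$ function $\Phi$ on $\R^2$ such that
$$\Phi(0,0)=0,\qquad\Phi_x(t,x)=\int_{-\infty}^xe(t,y)\,dy,\qquad\Phi_t(t,x)=-\int_{-\infty}^xq(t,y)\,dy.$$
It satisfies $|\Phi_t|\leq\Phi_x\leq E$ and
$$\partial_x^2\Phi=e,\qquad(\partial_t+v\partial_x)^2\Phi=\pi_v.$$
Since $e\geq0$ and $\pi_{\pm1}\geq0$, $\Phi$ is convex along horizontal lines and along null lines. For $|v|<1$, $\pi_v$ has no sign. We have the following substitute.

\begin{lemma}
\label{L:convex}
There exist $\beta\in(0,1)$ and $C>0$ such that, for all $(t,x)\in\R^2$ and $|v|\leq1$, the function $f(s)=\Phi(t+s,x+vs)$ satisfies
\begin{equation}
\label{eq:convex}
f(s)\leq\Big(1-\frac sS\Big)f(0)+\frac sSf(S)+CS^\beta,\qquad0<s\leq S.
\end{equation}
Furthermore, $D(s)=(f(s)-f(0))/s$ satisfies
\begin{equation}
\label{eq:quotients}
D(-S)-Cs^{\beta-1}\leq D(\pm s)\leq D(S)+Cs^{\beta-1},\qquad0<s\leq S.
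\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: penalization.} Since $\Phi$ is Lipschitz, it suffices to prove \eqref{eq:convex} for large $S$. With $\alpha$ as in Lemma \ref{L:small}, we let
$$\beta=\frac8{8+\alpha},\qquad K=S^\beta,\qquad\ell=K^{3/4},\qquad\eps=C_1K^{-1-\alpha/4},$$
where $C_1$ is a large constant. Thus $\eps S^2=C_1K$. Let $\eta_\ell=\ell^{-2}\eta(\cdot/\ell)$, where $\eta\geq0$ is smooth, supported in $[-1,1]^2$, with integral $1$. We let
$$\Psi(s,y)=(\Phi*\eta_\ell)(t+s,x+vs+y)-a(s),$$
where $a$ is the affine function for which $\Psi(0,0)=\Psi(S,0)=0$. Since $|\Psi_y|\leq E$, the function
$$\Psi(s,y)-\frac{y^2}{2K}-\eps s(S-s)$$
attains its maximum over $[0,S]\times\R$ at some point $(s_*,y_*)$. We show in Step 2 that $s_*\in\{0,S\}$. The maximum is then at most $E^2K/2$, so that $\Psi(s,0)\leq E^2K/2+\eps S^2\lesssim K$ on $[0,S]$. As $|\Phi*\eta_\ell-\Phi|\lesssim\ell\leq K$, this gives \eqref{eq:convex}.

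\emph{Step 2: there is no interior maximum.} Assume $0<s_*<S$, and let $(t_*,x_*)=(t+s_*,x+vs_*+y_*)$. Maximality in $s$ gives
\begin{equation}
\label{eq:maxs}
(\pi_v*\eta_\ell)(t_*,x_*)\leq-2\eps.
\end{equation}
Maximality in $y$ gives, for all $r>0$,
\begin{multline*}
\int(r-|y|)_+(e*\eta_\ell)(t_*,x_*+y)\,dy\\=\Psi(s_*,y_*+r)+\Psi(s_*,y_*-r)-2\Psi(s_*,y_*)\leq\frac{r^2}K.
\end{multline*}
Letting $r\to0$, we get $(e*\eta_\ell)(t_*,x_*)\leq1/K$. Taking $r=8\ell$, we get
$$\int_{|y|\leq4\ell}(e*\eta_\ell)(t_*,x_*+y)\,dy\leq\frac{16\ell}K=16K^{-1/4}.$$
Hence there is a time $t'$ with $|t'-t_*|\leq\ell$ at which the energy in $[x_*-3\ell,x_*+3\ell]$ is at most $16K^{-1/4}$. By \eqref{eq:speed}, the same bound holds on every horizontal section of the square $(t_*,x_*)+[-\ell,\ell]^2$. By Lemma \ref{L:small} and continuity, if $S$ is large, there is a single vacuum $\omega$ such that $|\phi-\omega|\lesssim K^{-\alpha/4}$ on this square. We convolve \eqref{eq:anyvacuum} with $\eta_\ell$ and put the operator $\Box$ on $\eta_\ell$. This yields
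$$(\pi_v*\eta_\ell)(t_*,x_*)\geq-CK^{-\alpha/4}K^{-1}-C\ell^{-2}\geq-2CK^{-1-\alpha/4},$$
with $C$ independent of $C_1$. For $C_1>C$, this contradicts \eqref{eq:maxs}.

\emph{Step 3: difference quotients.} If $s\leq S\leq2s$, \eqref{eq:convex} gives $D(s)\leq D(S)+Cs^{\beta-1}$. Since $\beta<1$, we can sum over dyadic scales, and the same inequality holds for all $S\geq s$ with a larger constant. In the same way, $D(-s)\geq D(-S)-Cs^{\beta-1}$. Finally, \eqref{eq:convex} applied on the segment $[-s,s]$ gives $D(-s)\leq D(s)+Cs^{\beta-1}$. These three inequalities imply \eqref{eq:quotients}.
\end{proof}

\subsection{Asymptotic velocities}
\label{SS:velocity}

\begin{proposition}
\label{P:velocity}
There is a nonnegative measure $\mu$ on $[-1,1]$, with mass $E$, such that
\begin{equation}
\label{eq:blowdown}
\lim_{\lambda\to+\infty}\frac1\lambda\Phi(\lambda t,\lambda x)=\Phi^\infty(t,x):=\int(x-ut)_+\,d\mu(u)
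\end{equation}
locally uniformly on $\{t>0\}$. If $-\infty\leq w<w'\leq+\infty$ are not atoms of $\mu$, then
\begin{equation}
\label{eq:distribution}
\lim_{t\to+\infty}\int_{wt}^{w't}e\,dx=\int_w^{w'}d\mu(u),\qquad\lim_{t\to+\infty}\int_{wt}^{w't}q\,dx=\int_w^{w'}u\,d\mu(u).
\end{equation}
\end{proposition}

\begin{proof}
Let $F_t(u)=\Phi(t,ut)/t$. If $|u|\leq1$, then $F_t(u)$ is bounded, and $F_t(u)\leq F_T(u)+Ct^{\beta-1}$ for $T\geq t$ by \eqref{eq:quotients}. Hence $F_t(u)$ has a limit $F(u)$ as $t\to+\infty$. By \eqref{eq:speed}, $(\Phi_t,\Phi_x)(t,ut)$ tends to $(0,0)$ if $u<-1$, and to $(-P,E)$ if $u>1$. So the limit also exists in these cases, and equals $0$ and $Eu-P$ respectively. The functions $F_t$ are convex and $E$-Lipschitz, so the convergence is locally uniform and $F$ is convex. This proves \eqref{eq:blowdown} with $\mu=F''$.

If $w\in\R$ is not an atom, $\Phi^\infty$ is differentiable at $(1,w)$. The functions in \eqref{eq:blowdown} are convex along both null directions, so their derivatives in these directions converge at $(1,w)$. Thus $\nabla\Phi(\lambda,\lambda w)\to\nabla\Phi^\infty(1,w)$, which gives \eqref{eq:distribution}.
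\end{proof}

We let $V$ be the set of all limits in $[-\infty,+\infty]$ of sequences $x_j/t_j$ such that $t_j\to+\infty$ and $d(\phi(t_j,x_j))\geq\delta$.

\begin{lemma}
\label{L:finite}
$V$ is a finite subset of $(-1,1)$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:small}, there is $c_0>0$ such that $d(\phi(t,x))\geq\delta$ implies $\int_{x-1}^{x+1}W(\phi(t))\geq c_0$. Since $W(\phi)\leq e\mp q$, \eqref{eq:distribution} shows that every $v\in V$ belongs to $[-1,1]$ and satisfies $(1\mp v)\mu(\{v\})\geq c_0$ for both signs. The lemma follows because $\mu$ is finite.
\end{proof}

Let $I$ be a component of $(-1,1)\setminus V$, and $I'\subset I$ a compact interval. For large $T$ we have $d(\phi)<\delta$ on the connected set $\{t\geq T,\ x/t\in I'\}$. By the choice of $\delta$, $\phi$ stays there within $\delta$ of a single vacuum $\omega_I$, which does not depend on $I'$. This proves the first assertion of Theorem \ref{T:sectors}.

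\section{Classification of the dynamics next to a massless vacuum}
\label{S:classification}

In Subsections \ref{SS:channel} and \ref{SS:rigidity}, $0$ is a massless vacuum and we use the notations \eqref{eq:order}.

\subsection{A nonlinear channel of energy}
\label{SS:channel}
Fix a nonnegative $\zeta\in C_0^\infty((2,3))$ with $\int\zeta^4=1$, and let $\chi(r)=\int_{-\infty}^r\zeta^4$.

\begin{lemma}
\label{L:channel}
Let $|v|<1$ and $0<c\leq\kappa_v/24$. Given $(t_0,x_0)\in\R^2$ and $L\geq1$, let
\begin{gather*}
\xi=x-x_0-v(t-t_0),\qquad\rho(t)=\sqrt{L^2+c^2(t-t_0)^2},\\
\EE(t)=\int\chi(\xi/\rho)\,e\,dx,\qquad\PP(t)=\int\chi(\xi/\rho)\,q_v\,dx.
\end{gather*}
Assume that $T>0$ and that $|\phi|\leq\delta$ on $\{|t-t_0|\leq T,\ 2\rho\leq\xi\leq3\rho\}$. Then
$$\int_{x_0+3L}^{+\infty}e(t_0,x)\,dx\leq\EE(t_0+T)+C\Big(\big|\PP(t_0+T)-\PP(t_0-T)\big|+L^{-2m-1}+T^{-1/2}\Big),$$
where $C$ does not depend on $t_0$, $x_0$, $L$ and $T$.
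\end{lemma}

\begin{proof}
Let $\psi=\rho^{-1}\zeta^4(\xi/\rho)$ and $J=\iint\psi e$. All double integrals are over $\{|t-t_0|\leq T\}$. By \eqref{eq:conservation},
$$\EE'=\int\psi\Big(q_v-\frac{\rho'\xi}\rho e\Big)dx,\qquad\PP'=\int\psi\Big(\pi_v-\frac{\rho'\xi}\rho q_v\Big)dx.$$
We have $|q_v|\leq2e$, and $|\rho'\xi/\rho|\leq3c$ on the support of $\psi$. Hence
\begin{equation}
\label{eq:fluxes}
\EE(t_0)\leq\EE(t_0+T)+3J,\qquad\iint\psi\pi_v\leq\PP(t_0+T)-\PP(t_0-T)+\frac{\kappa_v}4J.
\end{equation}
We multiply \eqref{eq:massless} by $\psi$ and integrate by parts. The boundary terms at $t=t_0\pm T$ are bounded by $\int\big(\psi|\phi\phi_t|+|\psi_t|\phi^2\big)dx\lesssim\rho^{-1/2}\lesssim T^{-1/2}$. Since $|\Box\psi|\lesssim\rho^{-3}\zeta^2(\xi/\rho)$, we get
$$\kappa_vJ\leq\iint\psi\pi_v+C\iint\rho^{-3}\zeta^2(\xi/\rho)\phi^2+CT^{-1/2}.$$
On the support of $\psi$, we have $\phi^{2n}\lesssim e$ and $\zeta^{2n}\lesssim\zeta^4$. As $\frac{2n}{n-1}=2m+2$, Young's inequality gives there, for any $\eps>0$,
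$$\rho^{-2}\zeta^2\phi^2\leq\eps\zeta^4e+C_\eps\rho^{-2m-2}.$$
The horizontal sections of this support have length at most $\rho$, and $\int_\R\rho^{-2m-2}dt\lesssim L^{-2m-1}$. Choosing $\eps$ small, we obtain
$$\frac{3\kappa_v}4J\leq\iint\psi\pi_v+CL^{-2m-1}+CT^{-1/2}.$$
Together with \eqref{eq:fluxes}, this proves the lemma.
\end{proof}

In the applications we use the inequality $2\rho(t)\geq L+c|t-t_0|$.

\subsection{Rigidity}
\label{SS:rigidity}

\begin{proposition}
\label{P:rigidity}
Let $U$ be a finite energy solution of \eqref{eq:main} with $U(0,+\infty)=0$, and let $e_U$ be its energy density. Assume that for some $v\in(-1,1)$,
\begin{equation}
\label{eq:nonrad}
\forall c>0,\qquad\lim_{t\to\pm\infty}\int_{vt+c|t|}^{+\infty}e_U(t,x)\,dx=0.
\end{equation}
Then $U\equiv0$, or $U(t,x)=H_v(x-vt)$ for a kink $H$.
\end{proposition}

\begin{proof}
\emph{Step 1: scale invariant decay.} Fix $\Lambda>1$ with $\Lambda|v|<1$, and $c\in(0,\kappa_v/24]$ with $6c\Lambda\leq1-\Lambda|v|$. The energy in $\{x\geq vt+c|t|+R\}$ tends to $0$ as $R\to+\infty$, uniformly in $t$. This follows from \eqref{eq:nonrad} for large $|t|$, and from \eqref{eq:speed} for bounded $t$. By Lemma \ref{L:small}, and since $U(t,+\infty)=0$, we can fix $R\geq1$ such that $|U|\leq\delta$ on this set.

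Let $t_0\in\R$ and $L\geq R+c|t_0|$. We apply Lemma \ref{L:channel} with $x_0=vt_0$. Its assumption holds for all $T$, because $2\rho(t)\geq R+c|t|$. By \eqref{eq:nonrad}, $\EE(t_0+T)$ and $\PP(t_0\pm T)$ tend to $0$ as $T\to+\infty$. Hence
$$\int_{vt_0+3L}^{+\infty}e_U(t_0,x)\,dx\lesssim L^{-2m-1}.$$
If $|t_0|\leq\Lambda x$ and $x$ is large, we can take $L=(1-\Lambda|v|)x/3$, and then $vt_0+3L\leq x$. We also have $|U(t,x)|^{n+1}\lesssim\int_x^{+\infty}|U|^n|U_x|\lesssim\int_x^{+\infty}e_U$, and $2m+1=m(n+1)$. Thus, for $|t|\leq\Lambda x$ and $x$ large,
\begin{equation}
\label{eq:decay}
\int_x^{+\infty}e_U(t,y)\,dy\lesssim x^{-2m-1},\qquad|U(t,x)|\lesssim x^{-m}.
\end{equation}

\emph{Step 2: regularity.} The region where \eqref{eq:decay} holds is stable under the maps $(t,x)\mapsto(t\mp\sigma,x+\sigma)$, $\sigma\geq0$. We let $\sigma\to+\infty$ in \eqref{eq:char}. The first term tends to $0$ in $L^2_x$ by \eqref{eq:decay}, so that in this region
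\begin{equation}
\label{eq:frominfinity}
\partial_\pm U(t,x)=-\int_0^{+\infty}W'\big(U(t\mp\sigma,x+\sigma)\big)\,d\sigma.
\end{equation}
If $U$ is $C^j$ and $|\nabla^iU|\lesssim x^{-m-i}$ for $i\leq j$, then $|\nabla^j(W'(U))|\lesssim x^{-m-2-j}$, and \eqref{eq:frominfinity} gives the same properties at order $j+1$. By induction, $U$ is smooth in a neighbourhood of
$$\CC(x_1)=\{(t,x):\ x\geq x_1,\ |t|\leq x\}$$
for large $x_1$, and on this set
\begin{equation}
\label{eq:symbol}
\forall j\geq0,\qquad|\nabla^jU|\leq C_jx^{-m-j}.
\end{equation}

\emph{Step 3: profiles at spatial infinity.} Write $U=x^{-m}f(s,y)$, with $s=\log x$ and $y=t/x\in[-1,1]$. By \eqref{eq:symbol}, $f$ and all its derivatives are bounded for large $s$. Equation \eqref{eq:main} becomes
\begin{multline*}
f_{ss}-2yf_{sy}-(2m+1)f_s-(1-y^2)f_{yy}+2(m+1)yf_y+m(m+1)f\\=bf^{2n-1}+O(e^{-ms}).
\end{multline*}
Multiplying by $(1-y^2)^mf_s$ and integrating by parts, we find that
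$$\mathcal L(s)=\frac12\int_{-1}^1\Big(f_s^2+(1-y^2)f_y^2+m(m+1)f^2-\frac bnf^{2n}\Big)(1-y^2)^m\,dy$$
satisfies
$$\mathcal L'(s)=2m\int_{-1}^1f_s^2\,(1-y^2)^{m-1}\,dy+O(e^{-ms}).$$
Since $\mathcal L$ is bounded and $m\leq1$, we have $\iint f_s^2\,dy\,ds<\infty$. The bounds on the derivatives then imply that $f_s(s,\cdot)\to0$ in $C^\infty([-1,1])$, and that $f(s,\cdot)$ stays in a compact subset of this space.

Let $f_\infty$ be a limit point of $f(s,\cdot)$ as $s\to+\infty$. Then $u=x^{-m}f_\infty(t/x)$ solves $\Box u=bu^{2n-1}$ for $|t|<x$. In the coordinates $(t,x)=(r\sinh\theta,r\cosh\theta)$, we have $u=r^{-m}g(\theta)$ with $g(\theta)=(\cosh\theta)^{-m}f_\infty(\tanh\theta)$. Therefore
$$g''=m^2g-bg^{2n-1},\qquad\lim_{\theta\to\pm\infty}(g,g')=(0,0).$$
The solutions of this problem are $0$ and $\pm A\cosh(\theta-\vartheta)^{-m}$, $\vartheta\in\R$. Thus $f_\infty$ is $0$ or $\pm f^\vartheta$, where
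$$f^\vartheta(y)=A(\cosh\vartheta-y\sinh\vartheta)^{-m}.$$
The set of limit points is compact and connected, and $f^\vartheta$ is positive with maximum $Ae^{m|\vartheta|}\geq A$. So this set is $\{0\}$, or is contained in $\{\iota f^\vartheta:\ |\vartheta|\leq C\}$ for one sign $\iota$. Changing $U$ into $-U$ and $W$ into $W(-\,\cdot)$, we may assume $\iota=+$.

Assume that the set is $\{0\}$. Then $N(x_1)=\sup_{\CC(x_1)}x^m|U|$ tends to $0$ as $x_1\to+\infty$. By \eqref{eq:frominfinity}, $|U_x|\lesssim N(x_1)^{2n-1}x^{-m-1}$ on $\CC(x_1)$. Integrating in $x$, we get $N(x_1)\lesssim N(x_1)^{2n-1}$. Hence $U=0$ on $\CC(x_1)$ for large $x_1$, and we go directly to Step 5.

\emph{Step 4: equality with a travelling tail for large $x$.} In the remaining case, $U\approx x^{-m}$ on $\CC(x_1)$ for large $x_1$. We can write there $U=k(z)$, with $k$ as in Subsection \ref{SS:stationary} and $z=z(t,x)\approx x$ smooth. As $x\to+\infty$,
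$$\partial_\pm z=-\frac{\partial_\pm U}{\sqrt{2W(U)}}=\frac{mf+(y\mp1)f_y}{\sqrt{b/n}\,f^n}+o(1).$$
The last fraction equals $e^{\mp\vartheta}$ when $f=f^\vartheta$. Therefore, on $\CC(x_1)$,
\begin{equation}
\label{eq:Qsmall}
\partial_\pm z\approx1,\qquad Q:=\partial_+z\,\partial_-z-1=o(1),
\end{equation}
where from now on $o(1)$ tends to $0$ as $x_1\to+\infty$, uniformly on $\CC(x_1)$. By \eqref{eq:symbol} and \eqref{eq:tail}, we also have $|\nabla^2z|\lesssim1/z$.

Since $k''=W'(k)$, equation \eqref{eq:main} is equivalent to $\partial_+\partial_-z=h(z)Q$. Let $B=\partial_+^2z$. Then
$$\partial_+Q=B\,\partial_-z+hQ\,\partial_+z,\qquad\partial_-B=\partial_+(hQ)=hB\,\partial_-z+(h'+h^2)Q\,\partial_+z.$$
Using $|k'|'=-h|k'|$, we deduce that $Y=|k'(z)|Q$ and $Z=|k'(z)|B/(\partial_+z)^2$ satisfy
\begin{equation}
\label{eq:YZ}
\partial_+Y=(1+Q)Z\,\partial_+z,\qquad\partial_-Z=\frac{(h'+h^2)Y-2hQZ}{1+Q}\,\partial_-z.
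\end{equation}
By the preceding bounds, the quantities
$$N_Y=\sup_{\CC(x_1)}z^{m+1}|Y|,\qquad N_Z=\sup_{\CC(x_1)}z^{m+2}|Z|$$
are finite. The integral curves of $\partial_\pm$ starting in $\CC(x_1)$ stay in $\CC(x_1)$. Along them, $z$ increases to $+\infty$, and $Y$ and $Z$ tend to $0$. We integrate \eqref{eq:YZ} along these curves, with $z$ as the variable of integration. By \eqref{eq:tail} and \eqref{eq:Qsmall},
$$N_Y\leq\frac{1+o(1)}{m+1}N_Z,\qquad N_Z\leq\frac{m(m+1)+o(1)}{m+2}N_Y+o(1)N_Z.$$
Hence $N_Z\leq\big(\frac m{m+2}+o(1)\big)N_Z$, and $N_Y=N_Z=0$ for large $x_1$. Then $\partial_+^2z=\partial_-\partial_+z=0$, so $\partial_+z$ is a positive constant, and $\partial_-z$ is its inverse. This means that, on $\CC(x_1)$,
\begin{equation}
\label{eq:affine}
U=k(z),\qquad z=\gamma_u(x-ut)+a,
\end{equation}
for some $u\in(-1,1)$ and $a\in\R$.

\emph{Step 5: continuation to the whole plane.} Let $z$ be the affine function in \eqref{eq:affine}, and $z_1>z_*$. Both $U$ and $k(z)$ are bounded solutions on $\mathcal D=\{|t|\leq x,\ z\geq z_1\}$. This set is stable under the forward flows of $\partial_\pm$ and $\partial_x$. Let $N(x)$ be the supremum of $|U-k(z)|$ on the vertical section of $\mathcal D$ at $x$. It vanishes for $x\geq x_1$, and by \eqref{eq:char},
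$$N(x)\lesssim\int_x^{x_1}(x'-x)N(x')\,dx',\qquad x\leq x_1.$$
By Gronwall's lemma, $N=0$. Thus $U=k(z)$ on $\{|t|\leq x,\ z>z_*\}$. In the case where $U=0$ on $\CC(x_1)$, the same argument gives $U=0$ on $\{|t|\leq x\}$.

Assumption \eqref{eq:nonrad} is invariant under translations in $x$. So the same alternative holds in each cone $\{|t|\leq x+R\}$, $R>0$. These cones are nested, hence the alternative and the parameters $u$, $a$ do not depend on $R$. We conclude that $U\equiv0$, or $U=k(z)$ on $\{z>z_*\}$. In the second case $k$ is bounded, because $U$ is. Thus $k$ is a kink, and $U$ is a travelling kink with velocity $u$. Finally, \eqref{eq:nonrad} fails as $t\to+\infty$ if $u>v$, and as $t\to-\infty$ if $u<v$.
\end{proof}

\subsection{Local limits do not radiate}
In this subsection $\phi$ is any finite energy solution, and no vacuum needs to be massless.

\begin{proposition}
\label{P:limits}
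Let $t_j\to+\infty$ and $x_j/t_j\to v\in(-1,1)$, and let $\phi_j=\phi(t_j+\cdot,x_j+\cdot)$. After extraction of a subsequence, there is a finite energy solution $U$ such that $\phi_j\to U$ locally uniformly on $\R^2$, $\|\vec\phi_j(0)-\vec U(0)\|_{(-R,R)}\to0$ for all $R>0$, and
\begin{equation}
\label{eq:localized}
\forall c>0,\qquad\lim_{s\to\pm\infty}\int_{|y-vs|\geq c|s|}e_U(s,y)\,dy=0.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: weak limits.} Extracting a subsequence, we may assume that $\phi_j\to U$ locally uniformly and that $\partial_\pm\phi_j(0)$ converge weakly in $L^2$. The limit data have finite energy by lower semicontinuity. Passing to the limit in d'Alembert's formula, we see that $U$ is the corresponding solution. We may also assume that the measures $\frac14\big(\partial_\pm(\phi_j-U)\big)^2(0,y)\,dy$ converge vaguely to measures $\sigma_\pm$. By \eqref{eq:char}, for each $s$,
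$$\partial_\pm(\phi_j-U)(s,y)-\partial_\pm(\phi_j-U)(0,y\pm s)\longrightarrow0\quad\text{in }L^\infty_{\rm loc}(dy).$$
Since $e=\frac14(\partial_+\phi)^2+\frac14(\partial_-\phi)^2+W(\phi)$, the energy density of $\phi_j(s)$ converges vaguely to
\begin{equation}
\label{eq:defect}
\nu_s=e_U(s,y)\,dy+\sigma_+(\cdot+s)+\sigma_-(\cdot-s).
\end{equation}
This measure has mass at most $E$.

\emph{Step 2: the limit energy moves with velocity $v$.} Extracting again, we may assume that $\Phi(t_j+\cdot,x_j+\cdot)-\Phi(t_j,x_j)$ converges locally uniformly to a function $\Psi$. Then $\partial_y^2\Psi(s,\cdot)=\nu_s$. Fix $y$, and apply \eqref{eq:quotients} at the point $(t_j,x_j+y)$ with $S=t_j/2$. By \eqref{eq:blowdown} and the homogeneity of $\Phi^\infty$, both $D(S)$ and $D(-S)$ tend to $\Phi^\infty(1,v)$. In the limit we obtain
$$\forall s,y\in\R,\qquad\big|\Psi(s,y+vs)-\Psi(0,y)-s\,\Phi^\infty(1,v)\big|\leq C|s|^\beta.$$
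Taking the second difference at $y=-r,0,r$ and dividing by $r$, we deduce
$$\bigg|\int\Big(1-\frac{|y-vs|}r\Big)_+d\nu_s(y)-\int\Big(1-\frac{|y|}r\Big)_+d\nu_0(y)\bigg|\leq\frac{4C|s|^\beta}r.$$
Letting $r\to+\infty$ shows that $\nu_s(\R)=\nu_0(\R)$. Taking $r=c|s|$ and using $\beta<1$, we then get
$$\lim_{s\to\pm\infty}\nu_s\big(\{|y-vs|\geq c|s|\}\big)=0.$$
By \eqref{eq:defect}, this gives \eqref{eq:localized}. The last two terms of \eqref{eq:defect} travel with velocities $\mp1$, so the choice $c<1-|v|$ also gives $\sigma_\pm=0$. This is the strong local convergence at $s=0$.
\end{proof}

\subsection{Proof of Theorem \ref{T:sectors}}
The set $V$ and the vacua $\omega_I$ were defined in Subsection \ref{SS:velocity}. Let $I=(v,v')$ be a component such that $\omega_I$ is massless. Translating $W$, we may assume $\omega_I=0$.

\medskip

\noindent\emph{Step 1: the sector carries no energy.} Let $w\in I$, and let $\Phi^\lambda(t,x)=\Phi(\lambda t,\lambda x)/\lambda$. By \eqref{eq:massless}, on any compact subset of $\{t>0,\ x/t\in I\}$ and for large $\lambda$,
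$$(\partial_t+w\partial_x)^2\Phi^\lambda+\frac{1-w^2}{6\lambda}\Box\big(\phi^2(\lambda t,\lambda x)\big)\geq\kappa_w\,\partial_x^2\Phi^\lambda.$$
Since $\phi$ is bounded, the second term tends to $0$ in the sense of distributions. By \eqref{eq:blowdown}, $(\partial_t+w\partial_x)^2\Phi^\infty=(x/t-w)^2\partial_x^2\Phi^\infty$. Hence $\big((u-w)^2-\kappa_w\big)d\mu(u)\geq0$ on $I$, and $\mu$ vanishes near $w$. We have proved
\begin{equation}
\label{eq:empty}
\mu(I)=0.
\end{equation}
Assertion (a) follows from \eqref{eq:distribution} and Lemma \ref{L:small}.

\medskip

\noindent\emph{Step 2: convergence along sequences.} Assume from now on that $v>-1$, so that $v\in V$. Fix $w\in I$, and let
$$X_0(t)=\max\{x\leq wt:\ |\phi(t,x)|\geq\delta\},$$
with $X_0(t)=-\infty$ if the set is empty. Two choices of $w$ give the same $X_0(t)$ for large $t$. Since $v\in V$,
\begin{equation}
\label{eq:limsup}
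\limsup_{t\to+\infty}X_0(t)/t\geq v.
\end{equation}
There are at most two kinks with $H(+\infty)=0$ and $|H(0)|=\delta$. They have opposite signs, and for each of them $|H|$ is strictly decreasing. We call them normalized kinks.

Let $t_j\to+\infty$ be such that $X_0(t_j)$ is finite. Then $|\phi(t_j,X_0(t_j))|=\delta$ for large $j$. After extraction, $X_0(t_j)/t_j$ tends to some $u\in V$, and $u\leq v$. Let $U$ be given by Proposition \ref{P:limits} with $x_j=X_0(t_j)$. We have $|U(0,0)|=\delta$, and $|U(0,y)|\leq\delta$ for $y\geq0$. Thus $U(0,+\infty)=0$ and $U\not\equiv0$. By Proposition \ref{P:rigidity}, there is a normalized kink $H$ such that
\begin{equation}
\label{eq:sequence}
\phi(t_j+s,X_0(t_j)+y)\longrightarrow H_u(y-us).
\end{equation}
The convergence is locally uniform, and holds in the norms $\|\cdot\|_{(-R,R)}$ at $s=0$.

\medskip

\noindent\emph{Step 3: convergence for all times.} We have $|H_u(-2-us)|>\delta$ for $|s|\leq1$. Arguing by contradiction with \eqref{eq:sequence}, we see that if $t$ is large and $X_0(t)$ is finite, then
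$$X_0(t+s)\geq X_0(t)-2\qquad\text{for }|s|\leq1.$$
Together with \eqref{eq:limsup}, this shows that $X_0(t)$ is finite for all large $t$. Exchanging the two times, we get $|X_0(t+s)-X_0(t)|\leq2$ for $|s|\leq1$.

Now $|H_u(y-us)|=\delta$ only for $y=us$. Hence, whenever \eqref{eq:sequence} holds,
\begin{equation}
\label{eq:increment}
\sup_{|s|\leq1}\big|X_0(t_j+s)-X_0(t_j)-us\big|\longrightarrow0,
\end{equation}
and $\phi(t_j+s,X_0(t_j+s))$ has the sign of $H$ for $|s|\leq1$ and large $j$. It follows that the sign of $\phi(t,X_0(t))$ is constant for large $t$, so $H$ does not depend on the sequence.

The oscillation of $X_0(t)/t$ over $[t,t+1]$ tends to $0$, so its limit points form an interval. This interval is contained in the finite set $V\cap(-1,v]$. By \eqref{eq:limsup}, $X_0(t)/t\to v$. Thus $u=v$ for every sequence, and \eqref{eq:sequence} and \eqref{eq:increment} hold as $t\to+\infty$ without extraction.

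The function $X_0$ is upper semicontinuous, hence measurable. For large $t$, let $X$ be its convolution with an even, smooth probability density supported in $[-1,1]$. By \eqref{eq:increment}, $X-X_0\to0$ and $X'\to v$. Therefore
\begin{equation}
\label{eq:local}
\forall R>0,\qquad\lim_{t\to+\infty}\big\|\vec\phi(t,X(t)+\cdot)-\vec H_v\big\|_{(-R,R)}=0.
\end{equation}

\medskip

\noindent\emph{Step 4: the energy ahead of the kink.} Fix $c\in(0,\kappa_v/24]$ with $v+4c<w$, and $L\geq1$. We apply Lemma \ref{L:channel} with $t_0$ large, $x_0=X(t_0)$ and $T=t_0/2$. For $|t-t_0|\leq T$, we have
$$|X(t)-X(t_0)-v(t-t_0)|\leq c|t-t_0|,\qquad3\rho(t)\leq3L+3ct.$$
So the zone $\{2\rho\leq\xi\leq3\rho\}$ lies in $\{X(t)+1\leq x\leq wt\}$, where $|\phi|\leq\delta$, and the lemma applies. At the times $t=t_0\pm T$, we have $2\rho\geq2ct/3$, and this zone lies in $\{(v+c/2)t\leq x\leq wt\}$. By \eqref{eq:distribution} and \eqref{eq:empty}, as $t_0\to+\infty$,
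$$\EE(t_0+T)\longrightarrow\mu((w,1]),\qquad\PP(t_0\pm T)\longrightarrow\int_{(w,1]}(u-v)\,d\mu(u).$$
The energy in $\{x\geq wt_0\}$ at time $t_0$ also tends to $\mu((w,1])$. Hence
$$\limsup_{t_0\to+\infty}\int_{X(t_0)+3L}^{wt_0}e(t_0,x)\,dx\leq CL^{-2m-1},$$
with $C$ independent of $L$. By Lemma \ref{L:small}, $\phi$ is also uniformly small on this interval when $L$ and $t_0$ are large. Since $\|\vec H_v\|_{(3L,+\infty)}\to0$ as $L\to+\infty$, we deduce \eqref{eq:conv} from \eqref{eq:local}. The statement at $v'$ follows by changing $x$ into $-x$. \qed

\subsection{Proof of Theorem \ref{T:main}}
Let $I=(v,1)$ be the last component of $(-1,1)\setminus V$, and let $w\in I$. By the definition of $V$ and Lemma \ref{L:finite}, $d(\phi(t,x))<\delta$ for all $x\geq wt$ when $t$ is large. By continuity, $|\phi-\omega|<\delta$ there, and $\omega_I=\omega$. By \eqref{eq:distribution} and \eqref{eq:empty},
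$$\lim_{t\to+\infty}\int_{wt}^{+\infty}(e-q)\,dx=\int_{(w,1]}(1-u)\,d\mu(u)=0.$$
Together with Lemma \ref{L:small}, this gives \eqref{eq:outgoing}. If $v>-1$, case (ii) follows from Theorem \ref{T:sectors} (b).

If $v=-1$, then $V$ is empty, and we can take $w=0$. The same argument with $e+q$ shows that $\phi(t)\to\omega$ uniformly on $\{x\leq0\}$ as well. With Theorem \ref{T:sectors} (a), we obtain case (i). \qed

\section{Further consequences}
\label{S:further}

Both corollaries use Bogomolny's decomposition. If $|v_0|<1$, $\gamma=\gamma_{v_0}$ and $\iota\in\{\pm1\}$, then
\begin{equation}
\label{eq:bogomolny}
\gamma(e-v_0q)=\frac\gamma2(\phi_t+v_0\phi_x)^2+\frac1{2\gamma}\Big(\phi_x-\iota\gamma\sqrt{2W(\phi)}\Big)^2+\iota\,\partial_xG(\phi).
\end{equation}
For a kink $H$, we have $M=|G(H(+\infty))-G(H(-\infty))|$. The energy and the momentum of $\vec H_v$ are $\gamma_vM$ and $v\gamma_vM$.

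\subsection{Asymptotic stability}
We prove Corollary \ref{C:stability}. Let $\iota$ be the sign of $H'$. Let $(f_j,g_j)$ be a sequence of data with the same limits as $H$, such that $\gamma(E-v_0P)\to M$. We translate them so that $f_j(0)=H(0)$. By the conservation laws, \eqref{eq:orbital} follows for small $\eta$ once we know that $\|(f_j,g_j)-\vec H_{v_0}\|_\R\to0$.

The functions $f_j$ are uniformly bounded. Integrating \eqref{eq:bogomolny}, we see that $g_j+v_0f_j'$ and $f_j'-\iota\gamma\sqrt{2W(f_j)}$ tend to $0$ in $L^2$. By Gronwall's lemma, $f_j\to H_{v_0}$ in $H^1_{\rm loc}$. Moreover,
$$\int\Big(\frac1{2\gamma}(f_j')^2+\gamma W(f_j)\Big)dx\leq M+o(1),$$
and the same integral equals $M$ for $H_{v_0}$. Thus the contribution of $\{|x|\geq R\}$ is small when $R$ and $j$ are large. This contribution controls the $L^2$ norm of $f_j'$ and the variation of $G(f_j)$ on $\{|x|\geq R\}$, and the desired convergence follows.

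By reflection, we may assume that $H(+\infty)$ is massless. The two limits of $\phi$ are distinct, so case (ii) of Theorem \ref{T:main} holds, with some kink $\widetilde H$ and velocity $v_+$. We have $\widetilde H(+\infty)=H(+\infty)$, and by \eqref{eq:orbital} the range of $\widetilde H$ lies within $\eps$ of the range of $H$. We may assume that $\eps$ is small, and then $\widetilde H$ is a translate of $H$ by Proposition \ref{P:kinks}. Since $e-v_0q\geq0$, \eqref{eq:conv} gives
$$M+\eta\geq\gamma_{v_0}\gamma_{v_+}(1-v_0v_+)M=M\cosh\big(\tanh^{-1}v_+-\tanh^{-1}v_0\big).$$
Hence $|v_+-v_0|\leq\eps$ for small $\eta$. Negative times are treated by time reversal. \qed

\subsection{The massless vacuum sector}
We prove Corollary \ref{C:vacuum}. Assume that case (i) does not hold. Then case (ii) holds for both $\phi(t,x)$ and $\phi(t,-x)$. This gives a kink at a position $X_+(t)$ with the vacuum $0$ on its right, and a kink at a position $X_-(t)$ with the vacuum $0$ on its left.

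For large $R$ and $t$, $|\phi(t,X_+(t)-R)|$ is close to $1$, while $|\phi(t,x)|$ is close to $0$ for all $x\leq X_-(t)-R/2$. Thus $X_+(t)-X_-(t)\geq R/2$ for large $t$, and $X_+-X_-\to+\infty$. Since $\phi(t,\pm\infty)=0$, we also obtain
$$\liminf_{t\to+\infty}\int|\partial_xG(\phi(t))|\,dx\geq2M,\qquad M=\int_0^1s^n(1-s^2)\,ds.$$
By \eqref{eq:bogomolny}, $\int|\partial_xG(\phi)|\,dx\leq\gamma_{v_0}(E-v_0P)$ for all $v_0\in(-1,1)$. The infimum of the right-hand side over $v_0$ is $\sqrt{E^2-P^2}$, which concludes the proof. \qed

\end{document}
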